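\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\vb}{\bar v}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}
\newtheorem{prop}[lem]{{\sc Proposition}}

\title[Spectral determination of ellipses]
{Spectral determination of ellipses among strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an ellipse of any eccentricity is determined by its Dirichlet spectrum, and also by its Neumann spectrum, among all smooth strictly convex plane domains. As consequences, every continuous isospectral deformation of an ellipse through smooth domains is trivial, and ellipses of eccentricity at most $1/\sqrt3$ are spectrally determined among all smooth domains.
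\end{abstract}

\maketitle

In this article a domain is a bounded connected open set $\Omega\subset\R^2$ with $C^\infty$ boundary. It is called strictly convex if the curvature $\kappa$ of $\partial\Omega$ is everywhere positive. We fix either the Dirichlet or the Neumann condition, and call two domains isospectral if their Laplacians have the same eigenvalues with the same multiplicities. A domain is spectrally determined within a class of domains if every member of the class isospectral to it is congruent to it.

Hezari and Zelditch \cite{HZ1} proved that an isospectral $C^1$ deformation of an ellipse has vanishing first variation, provided that it preserves the two reflection symmetries. Our main result is a global uniqueness theorem. The competing domain need not be symmetric, analytic, or close to the ellipse.

\begin{maintheo}\label{MAIN}
Let $E$ be any ellipse. A strictly convex domain with the same Dirichlet spectrum as $E$, or with the same Neumann spectrum as $E$, is congruent to $E$.
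\end{maintheo}

In \S\ref{LAST} we deduce two statements in which convexity is not assumed.

\begin{maincor}\label{LOCAL}
For every ellipse $E$ there is $\delta>0$ such that any domain isospectral to $E$, whose boundary lies in the $\delta$-neighborhood of $\partial E$, is congruent to $E$. Consequently, if $\Omega_\epsilon$, $0\le\epsilon\le1$, are isospectral domains, $\Omega_0=E$, and $\partial\Omega_\epsilon$ is continuous in $\epsilon$ for the Hausdorff distance, then every $\Omega_\epsilon$ is congruent to $E$.
\end{maincor}

\begin{maincor}\label{EXPLICIT}
An ellipse of eccentricity at most $1/\sqrt3$ is determined among all domains by its Dirichlet spectrum, and also by its Neumann spectrum.
\end{maincor}

Corollary \ref{LOCAL} answers the question whether every ellipse is spectrally rigid \cite[\S5.1]{Ze}. It removes the symmetry assumption of \cite{HZ1}, and it excludes the flat and the non-differentiable deformations that were left open there.

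The two strongest earlier results known to us are perturbative. Hezari and Zelditch \cite{HZ2} showed that ellipses of sufficiently small eccentricity are spectrally determined among all domains. Koval \cite{Ko} showed that, apart from a countable set of eccentricities, an ellipse is spectrally determined among domains sufficiently close to it in a smooth topology. Both proofs extract rational caustics from the spectrum and then apply a local form of Birkhoff's conjecture, in the line of \cite{ADK,KS}. Rigidity of the length spectrum under smooth deformations of an ellipse is proved in \cite{KS}, and further results on isospectral deformations are in \cite{PT,V1}. A proof of Birkhoff's conjecture for tables with a full collar of caustics has recently been announced \cite{OAI}. We use no form of that conjecture, and we do not need to show that an isospectral domain is integrable.

\subsection{An extremal property of the ellipse}

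The new ingredient is a sharp inequality among six classical invariants. Let $s$ be arclength, $L$ the perimeter and $|\Omega|$ the area. For strictly convex $\Omega$ put
\begin{equation}\label{INV}
\begin{gathered}
H=\int\kappa^2\,ds,\qquad
\I_3=\int\kappa^{2/3}\,ds,\qquad
\I_5=\int\Big(9\kappa^{4/3}+\frac{8\kappa_s^2}{\kappa^{8/3}}\Big)ds,\\
\I_7=\int\Big(9\kappa^2+\frac{24\kappa_s^2}{\kappa^2}+\frac{24\kappa_{ss}^2}{\kappa^4}
-\frac{144\kappa_s^2\kappa_{ss}}{\kappa^5}+\frac{176\kappa_s^4}{\kappa^6}\Big)ds,
\end{gathered}
\end{equation}
the integrals being over $\partial\Omega$. The quantities $|\Omega|,L,H$ are heat invariants. The other three are the first invariants of Marvizi and Melrose \cite{MM}, in the form and numbering of Sorrentino \cite{So}.

\begin{maintheo}\label{INEQ}
Let $\Omega$ be a strictly convex domain for which $|\Omega|$, $L$, $H$, $\I_3$ and $\I_5$ take the same values as for an ellipse $E$. Then
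$$\I_7(\Omega)\ge\I_7(E),$$
with equality only if $\Omega$ is congruent to $E$.
\end{maintheo}

The idea of obtaining spectrally determined domains as extremals of these invariants goes back to \cite{MM}. What makes it work for the ellipse is the inclusion of $H$: every ellipse is a critical point of a linear combination of $L,H,\I_3,\I_5,\I_7$. Marvizi and Melrose proved that their invariants are spectral under a non-coincidence condition on the length spectrum. Zhou \cite[Proposition 2]{Zh} recently removed that condition in the Dirichlet case. We recall his argument in \S\ref{WAVE}, since we also need the Neumann case.

\subsection{Obstacles and the route taken}

The quadratic form at the critical point just mentioned is indefinite, and the condition that the boundary curve closes up has to be used in a nonlinear way. It enters through two first order inequalities, one based on affine invariance (\S\ref{AFFSEC}) and one on M\"obius invariance (\S\ref{MOBSEC}). After subtracting multiples of these, we write what remains as the integral of two squares with variable coefficients (\S\ref{SQSEC}). One of the coefficients is positive only when the curvature is not too large. We prove positivity as long as $\kappa^{2/3}<\frac{14}{5}\max_{\partial E}\kappa^{2/3}$ (\S\ref{POSSEC}), and we show that a competitor must obey this bound (\S\ref{APSEC}).

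\subsection{Convexity issues}

One expects every ellipse to be spectrally determined among all domains. We do not prove this for eccentricity greater than $1/\sqrt3$. By Theorem \ref{MAIN}, what is missing is exactly the statement that a domain isospectral to an ellipse has positive curvature. The heat invariants give this in the situations of Corollaries \ref{LOCAL} and \ref{EXPLICIT}. We do not know how to prove it in general.

\section{Invariants of the heat and wave traces}

\subsection{Heat invariants}\label{HEAT}

The first six coefficients in the expansion of $\Tr e^{t\Delta}$ as $t\to0^+$ are non-zero universal multiples of
\begin{equation}\label{HEATINV}
|\Omega|,\quad L,\quad \int\kappa\,ds,\quad\int\kappa^2ds,\quad\int\kappa^3ds,\quad
\int(\kappa_s^2-\gamma\kappa^4)\,ds.
\end{equation}
Here $\gamma=37/8$ for the Dirichlet condition and $\gamma=269/152$ for the Neumann condition; see \cite{Sm}, and the flat two-dimensional case of the formulae in \cite{BG,BGKV}. The last two invariants are needed only for the corollaries, and there we use only that $0\le\gamma\le37/8$. By the third invariant, a domain isospectral to an ellipse is simply connected.

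\subsection{The wave trace near the perimeter}\label{WAVE}

Let $\Omega$ be strictly convex. Let $t_q$ and $T_q$ be the least and greatest lengths of periodic billiard orbits with $q$ reflections and winding number one, and put $J_q=[t_q,T_q]\subset(0,L)$. We use three known results.

\medskip
\noindent(a) As $q\to\infty$, one has $T_q-t_q=O(q^{-\infty})$ and $L-T_q\sim\sum_{j\ge1}c_jq^{-2j}$ \cite[\S5]{MM}. By \cite[Theorem 1]{So},
$$3!\,c_1=\frac{\I_3^3}{4},\qquad 5!\,c_2=-\frac{\I_3^4\,\I_5}{144},\qquad
7!\,c_3=\frac{\I_3^5\,(14\,\I_5^2-81\,\I_3\I_7)}{25920}.$$
In particular $c_1>0$, and $c_1,c_2,c_3$ determine $\I_3,\I_5,\I_7$.

\medskip
\noindent(b) For $t>0$, the singular support of $W(t)=\Tr\cos(t\sqrt{-\Delta})$ lies in the closure of the set of lengths of periodic orbits \cite{AM}.

\medskip
\noindent(c) Suppose that $q$ is large and that $J_q$ is at positive distance from the lengths of all periodic orbits other than those defining it. Then near $J_q$, modulo a smooth function,
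\begin{equation}\label{PARAM}
W(t)=\Re\Big\{C_q\int_0^\infty\!\!\int_{\partial\Omega}e^{i\tau(t-\psi_q(s))}a(s,\tau)\,ds\,d\tau\Big\}.
\end{equation}
Here $C_q\ne0$, $\psi_q$ is a smooth function with range $J_q$, and $a$ is a classical symbol with principal part $\tau^{1/2}a_0(s)$, $a_0>0$. This is from \cite[\S6]{MM}, with the order of the symbol corrected in \cite[Theorem 5.1]{HZ2} and \cite[Theorem 1.3]{V2}. The formula has the same form for both boundary conditions, since changing the condition preserves the canonical relation of the $q$ times reflected wave and multiplies its principal symbol by $(-1)^q$ \cite[Corollary 4.3]{GM}.

\begin{prop}[cf.\ \cite{MM,Zh}]\label{MMINV}
Isospectral strictly convex domains $\Omega,\Omega'$ have the same $\I_3$, $\I_5$ and $\I_7$.
\end{prop}

\begin{proof}
First, \eqref{PARAM} is singular somewhere in $J_q$. Otherwise its inner integral would decrease rapidly in $\tau$, so that $\int e^{-i\tau\psi_q}a_0\,ds=O(|\tau|^{-1})$. The push-forward of $a_0\,ds$ by $\psi_q$ would then have an $L^2$ density, and would give mass $o(\sqrt\epsilon)$ to $[T_q-\epsilon,T_q]$. But this mass is at least a constant times $\sqrt\epsilon$, because $T_q$ is the maximum of the smooth function $\psi_q$.

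The two domains have the same perimeter $L$. In either one, a chord of length $l$ meeting the boundary at angles $\varphi,\varphi'$ satisfies $l\asymp\sin\varphi$ and $|\log(\sin\varphi'/\sin\varphi)|\le Cl$. Hence all chords of a periodic orbit with $n$ reflections and length in $[L/2,L]$ have length $\asymp1/n$. If $n$ exceeds some $n_0$, the orbit follows the boundary in one direction, and its length is close to $L$ times its winding number. The winding number is therefore one.

Let $K$ be the closure of the set of lengths in $[L/2,L]$ of orbits with $n\le n_0$, in both domains. These are critical values of finitely many length functions, on compact sets of polygons near which those functions are $C^\infty$. By Yomdin's theorem \cite{Y}, the critical values of a $C^j$ function on a closed $n$-ball have upper box dimension at most $n/j$. So $K$ has box dimension zero.

By (a), the gaps between the $J_q$ with $Q\le q\le2Q$ have size $\asymp Q^{-3}$. Hence only $O(Q^{1/2})$ of these intervals meet $K$. Call the other indices good. For large good $q$, (c) applies, and $W$ is singular at a point of $J_q$. By (b) for $\Omega'$, that point lies in an interval $J'_p$ of $\Omega'$, and $p=p(q)\to\infty$. Now (a) gives
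$$p(q)=\alpha q+O(1/q),\qquad \alpha=(c_1'/c_1)^{1/2}.$$
There are arbitrarily large consecutive good indices, so $\alpha$ is an integer. By symmetry so is $1/\alpha$. Thus $p(q)=q$ for large good $q$, and $c_j=c_j'$ for all $j$.
\end{proof}

\section{Proof of Theorem \ref{INEQ}}

If $E$ is a disc, the isoperimetric inequality gives the result. Throughout this section $E$ is not a disc, $\Omega$ satisfies the hypotheses of Theorem \ref{INEQ}, and $\I_7(\Omega)\le\I_7(E)$. We must show that $\Omega$ is congruent to $E$. For a functional $\Phi$ of the domain we write $\Phi_E$ for its value on $E$, and
$$[\Phi]=\Phi(\Omega)-\Phi(E).$$

\subsection{The invariants in Lazutkin's coordinate}

Let $\theta\in\R/2\pi\Z$ be the angle of the outer normal, and put
$$v=\kappa^{1/3},\qquad y=v^2,\qquad w=\log v,\qquad dx=v^2\,ds=\frac{d\theta}{v}.$$
Thus $x$ is Lazutkin's coordinate, without normalization. (The pair $x,w$ is also used in \cite{OAI,Zh}.) We have $w_x=v_\theta$, $v_x=y_\theta/2$, and
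$$U:=\frac{v_{xx}}v=w_{xx}+w_x^2=\frac{y_{\theta\theta}}2.$$
The boundary is a closed curve, so
\begin{equation}\label{CLOSED}
\int v\,dx=2\pi,\qquad\int v^{-3}e^{i\theta}\,d\theta=0.
\end{equation}
Note that $L=\int y^{-1}dx$ and $H=\int y^2dx$, and define
$$X=\int dx=\I_3,\qquad M=\int y\,dx,\qquad N=\int v_x^2\,dx=-\int Uy\,dx.$$
Since $\kappa_s=3v^5w_x$ and $\kappa_{ss}=3v^7(w_{xx}+5w_x^2)$, the last three terms of $\I_7$ add up to $216(U^2-10w_x^2w_{xx})\,dx$. Dropping exact derivatives, we get
\begin{equation}\label{INVX}
\I_5=9M+72\int U\,dx,\qquad \I_7=9H+216\Big(N+\int U^2dx\Big).
\end{equation}

An ellipse with semi-axes $a>b$ has support function $h=(a^2\cos^2\theta+b^2\sin^2\theta)^{1/2}$, and $v=(ab)^{-2/3}h$. We rescale both domains by the same factor so that on $E$
$$y=\cos^2\theta+k^2\sin^2\theta,\qquad k=b/a\in(0,1).$$
Put $A=1+k^2$, $B=k^2$, and
$$P=(1-y)(y-k^2)=-y^2+Ay-B,\qquad R=U+2y-A.$$
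On $E$ we have $v_x^2=P$ and $R=0$.

By hypothesis $[X]=[H]=0$. By \eqref{INVX}, $[\int U\,dx]=-[M]/8$ and $[\int U^2dx]\le-[N]$. Expanding $R^2$, we obtain the basic inequality
\begin{equation}\label{BASIC}
\int_{\partial\Omega}R^2\,dx=\Big[\int R^2\,dx\Big]\le-5[N]-\frac{15}4A[M].
\end{equation}

We shall need the number
\begin{equation}\label{VBAR}
\vb=\int_k^1\sqrt P\,dv\Big/\int_k^1\sqrt P\,\frac{dv}v\ \in(k,1).
\end{equation}

\begin{lem}\label{MEAN}
We have $N_E=\pi(1-k)^2\vb$ and
$$k^2+\frac4{3\pi}(1-k^2)\le\vb\le\frac{1+k}2.$$
\end{lem}

\begin{proof}
The number $\vb$ is the mean of $\sqrt y$ for the measure $\sqrt P\,dy/y$ on $[k^2,1]$. This measure has mass $\frac\pi2(1-k)^2$, and $N_E=4\int_k^1\sqrt P\,dv$, which gives the first formula. The mean of $y$ is $(1+k)^2/4$, which gives the upper bound.

For the lower bound write $y=k^2+(1-k^2)t$. By concavity, $\sqrt y\ge k^2+(1-k^2)\sqrt t$. The measure is a constant times the product of $\sqrt{(1-t)/t}\,dt$ with the increasing function $t/y$. So the mean of $\sqrt t$ is at least its mean for $\sqrt{(1-t)/t}\,dt$, which is $4/(3\pi)$.
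\end{proof}

\subsection{An affine inequality}\label{AFFSEC}

This is the only place in the non-circular case where the area is used.

\begin{lem}\label{AFF}
$\displaystyle\Big[\int\frac{v_x^2+P}{v}\,dx\Big]\ge0$.
\end{lem}

\begin{proof}
Let $\ell=\int v^{-2}d\theta=\int v\,ds$ be the affine perimeter. Then
$$\int\frac{v_x^2+P}v\,dx=2\pi A-B\ell-\int(v^2-v_\theta^2)\,d\theta.$$
The affine isoperimetric inequality and Minkowski's inequality for mixed areas (see \cite{Sch}) give
$$\ell^3\le8\pi^2|\Omega|,\qquad 2|\Omega|\int(v^2-v_\theta^2)\,d\theta\le\Big(\int v\,ds\Big)^2=\ell^2.$$
Minkowski's inequality applies although $v$ need not be a support function, because adding to $v$ a large multiple of the support function of $\Omega$ does not change the difference of the two sides. Both inequalities are equalities on $E$, where $v$ is proportional to $h$. Since $|\Omega|=|E|$, the lemma follows.
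\end{proof}

\subsection{A M\"obius inequality}\label{MOBSEC}

With $u=\sqrt v$, consider
$$Y=\int(U-y)\,dx=\int\Big(\frac{v_\theta^2}v-v\Big)d\theta=\int(4u_\theta^2-u^2)\,d\theta,$$
together with $X=\int u^{-2}d\theta$ and $L=\int u^{-6}d\theta$. These make sense for any positive function on the circle. The invariance of $X$ and $Y$ under M\"obius maps of the circle is classical, and is related to the known inequality $XY\ge-4\pi^2$ (cf.\ \cite{EHL}). We need a refinement that takes $L$ into account.

\begin{lem}\label{MOB}
$[Y]\ge0$. Since $[Y]=-\frac98[M]$, it follows that $[M]\le0$.
\end{lem}

\begin{proof}
We use only \eqref{CLOSED} and $[X]=[L]=0$.

\smallskip
\noindent{\it Step 1: the family of ellipses.} Ellipses correspond to $y=\alpha(1+r\cos2\theta)$ with $\alpha>0$ and $0\le r<1$. The integrals $\Gamma_p=\int(1+r\cos2\theta)^{-p}d\theta$ satisfy $r\Gamma_p'=p(\Gamma_{p+1}-\Gamma_p)$. Hence, by the Cauchy--Schwarz inequality,
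$$r\frac d{dr}\log\frac L{X^3}=\frac32\Big(\frac{\Gamma_{5/2}}{\Gamma_{3/2}}-\frac{\Gamma_{3/2}}{\Gamma_{1/2}}\Big)>0\qquad(r>0).$$
In particular $L_E/X_E^3>1/(4\pi^2)$, which is the value for constant $u$.

For constants $A',B'$, the Euler--Lagrange equation of $Y+A'X-B'L$ has the first integral $4u_\theta^2=-u^2+A'u^{-2}-B'u^{-6}+c$. In terms of $y=u^4$ it reads
\begin{equation}\label{FIRST}
\tfrac14y_\theta^2=-y^2+A'y-B'+c\,y^{3/2}.
\end{equation}
An ellipse with $r>0$ satisfies \eqref{FIRST}, and hence the Euler--Lagrange equation, with $c=0$, $A'=2\alpha$ and $B'=\alpha^2(1-r^2)>0$. So $dY=B'\,dL$ along the family of ellipses with fixed $X$. On this family, $Y$ is therefore an increasing function of $L$.

\smallskip
\noindent{\it Step 2: a change of angle.} Let $v$ belong to $\Omega$. The functions $g/v$, with $g=a_0+a_1\cos\theta+a_2\sin\theta$, form a three-dimensional Chebyshev system on the circle. Choose the best uniform approximation to the constant $1$. The error is less than $1$, so $g>0$. By the alternation theorem \cite[Chapter 3]{Ch}, $v/g$ takes its maximum and minimum alternately at four points of the circle. This property is kept when we multiply $g$ by a positive constant to arrange that $a_0^2-a_1^2-a_2^2=1$. Then
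$$\int\frac{d\theta}g=2\pi,\qquad 2gg_{\theta\theta}-g_\theta^2-1=-g^2.$$
Define a new angle by $d\tilde\theta=d\theta/g$, and regard $\tilde v=v/g$ as a function of $\tilde\theta$. Denote its functionals by $\tilde X,\tilde Y,\tilde L$. Clearly $\tilde X=X$. An integration by parts gives
$$\tilde Y=\int\Big(\frac{(v_\theta-vg_\theta/g)^2}v-\frac v{g^2}\Big)d\theta
=\int\Big(\frac{v_\theta^2}v+v\,\frac{2gg_{\theta\theta}-g_\theta^2-1}{g^2}\Big)d\theta=Y.$$
By \eqref{CLOSED},
$$\tilde L=\int g^2v^{-3}d\theta=a_0^2L+\int(g-a_0)^2v^{-3}d\theta\ge L.$$

\smallskip
\noindent{\it Step 3: rearrangement.} The function $\tilde u=\sqrt{\tilde v}$ takes each value strictly between its extremes at least four times. Let $u^*$ be the non-increasing Lipschitz function on $[0,\pi/2]$ with $4|\{u^*>t\}|=|\{\tilde u>t\}|$. For almost every $t$ in the range,
$$\sum_{\tilde u=t}|\tilde u'|\ge16\Big(\sum_{\tilde u=t}|\tilde u'|^{-1}\Big)^{-1}\ge4\,|(u^*)'|\big|_{u^*=t}.$$
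Integrating in $t$, we find that $Y(\Omega)\ge Y_0$, where $Y_0$ is the infimum of $4\int_0^{\pi/2}(4u_\theta^2-u^2)\,d\theta$ over positive $u\in H^1(0,\pi/2)$ with
$$4\int_0^{\pi/2}u^{-2}d\theta=X,\qquad4\int_0^{\pi/2}u^{-6}d\theta=\tilde L.$$

\smallskip
\noindent{\it Step 4: the minimizer.} An admissible $u$ has $\min u\le(2\pi/X)^{1/2}$, and Wirtinger's inequality gives $\|u-\min u\|_2\le\|u_\theta\|_2$. So a minimizing sequence is bounded in $H^1$, and a subsequence converges weakly and uniformly. The limit $u$ has $\int u^{-2}<\infty$ by Fatou's lemma. It is positive, since a zero at $\theta_0$ would give $u^2\le C|\theta-\theta_0|$. Thus a minimizer exists, and by rearranging we may take it non-increasing.

It is not constant, because $\tilde L/X^3>1/(4\pi^2)$. The gradients of the two constraints are therefore independent. So $u$ solves the Euler--Lagrange equation of Step 1 for some $A',B'$, with $u_\theta=0$ at both ends. At an interior zero of $u_\theta$, monotonicity would force $u_{\theta\theta}=0$, and $u$ would be constant. Hence $u_\theta<0$ in the interior.

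Let $y_0>y_1$ be the end values of $y=u^4$. The right side of \eqref{FIRST} vanishes at $y_0$ and $y_1$, so it equals $(y_0-y)(y-y_1)-c\,\chi(y)$, where $\chi$ is the linear interpolant of $y^{3/2}$ at $y_0,y_1$ minus $y^{3/2}$. By strict convexity, $\chi>0$ on $(y_1,y_0)$. Now
$$\frac\pi2=\int_{y_1}^{y_0}\frac{dy}{2\sqrt{(y_0-y)(y-y_1)-c\,\chi(y)}}.$$
The integral is strictly increasing in $c$ and equals $\pi/2$ for $c=0$. So $c=0$, and $y=y_0\cos^2\theta+y_1\sin^2\theta$. Thus $Y_0$ is the value of $Y$ on an ellipse with the same $X$ as $E$ and with perimeter $\tilde L\ge L_E$. By Step 1, $Y_0\ge Y_E$.
\end{proof}

\subsection{A bound for the curvature}\label{APSEC}

\begin{lem}\label{APRIORI}
On $\partial\Omega$ we have $y<14/5$.
\end{lem}

\begin{proof}
By \eqref{BASIC},
\begin{equation}\label{ENERGY}
N+\tfrac34AM\le N_E+\tfrac34AM_E.
\end{equation}
We combine this with the fact that, for periodic $f$,
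\begin{equation}\label{OSC}
\max f^2-\min f^2\le\int|ff_x|\,dx\le\frac1{\sqrt{3A}}\int\big(f_x^2+\tfrac34Af^2\big)dx.
\end{equation}

Suppose first that $k\le1/6$. On $E$, integrating $v_x^2=P$, $Ry=0$ and $w_{xx}=B/y-y$ gives
$$N_E=-H+AM_E-BX,\qquad N_E=2H-AM_E,\qquad M_E=BL.$$
Hence $3N_E=AM_E-2BX$. Also $M_E=\int(\cos^2\theta+k^2\sin^2\theta)^{1/2}d\theta$ is increasing and convex in $k$, so $4\le M_E\le4+(2\pi-4)k<4.381$. On $\partial\Omega$ we have $\min y\le X/L\le BX/4$. Taking $f=v$ in \eqref{OSC},
$$\max y\le\frac{BX}4+\frac{\frac{13}{12}AM_E-\frac23BX}{\sqrt{3A}}
\le\frac{13}{12}\sqrt{\frac A3}\,M_E\le\frac{13}{12}\sqrt{\frac{37}{108}}\cdot4.381<2.78.$$

Suppose now that $k\ge1/6$. On both domains the mean of $v$ with respect to $dx$ is $\mu=2\pi/X$, and $\int(v-\mu)^2dx=M-2\pi\mu$. By Gauss's formula, $\mu$ is the arithmetic-geometric mean of $1$ and $k$. Two steps of the iteration give
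$$\mu\le\tfrac14(1+\sqrt k)^2,\qquad
\frac{\sqrt A}{\mu^2}\le\frac{2\sqrt{1+k^2}}{\sqrt k\,(1+k)}<4.26,$$
where we used that the last fraction decreases in $k$. On $E$ the function $v$ has period $X/2$, so Wirtinger's inequality gives $M_E-2\pi\mu\le N_E/(4\mu^2)$. Take $f=v-\mu$ in \eqref{OSC}, and use \eqref{ENERGY} and Lemma \ref{MEAN}:
$$(\max v-\mu)^2\le\frac{N_E}{\sqrt3}\Big(1+\frac{3\sqrt A}{16\mu^2}\Big)
\le\frac{1.8\,\pi}{2\sqrt3}(1-k)^2(1+k)\le1.69\,(1-k)^2(1+k).$$
Thus
$$\max v\le\tfrac14(1+\sqrt k)^2+1.3\,(1-k)\sqrt{1+k}.$$
For $k\ge1/6$ the first term has derivative less than $0.87$, and the second has derivative less than $-0.90$. So the right side is largest at $k=1/6$, where it is less than $1.67$. Finally, $1.67^2<2.8$.
\end{proof}

\subsection{A sum of two squares}\label{SQSEC}

We now regard $v=e^w$, $y=e^{2w}$ and
$$V=P/y=A-y-B/y$$
as functions of $w\in\R$, and write a dot for $d/dw$. The function $V$ is positive exactly for $k<v<1$, and has simple zeros at $v=k$ and $v=1$. Define
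$$z(w)=-\frac{15}2\,|V|^{-3/2}\int_0^w\sgn(V)\,|V|^{1/2}\,(y-\vb v)\,dw.$$
By \eqref{VBAR}, the integral vanishes at both zeros of $V$. Near such a zero $w_1$ it is $|w-w_1|^{3/2}$ times an analytic function. So $z$ is real analytic on $\R$, and
\begin{equation}\label{ODE}
\tfrac23V\dot z+\dot Vz=-5(y-\vb v).
\end{equation}
Put $\Lambda=z(2-z)-\frac23\dot z$.

\begin{lem}\label{SQUARES}
For every strictly convex domain, with $\sigma=w_x^2-V$,
\begin{equation}\label{SOS}
\int\Big(R^2+5\Big(1-\frac\vb v\Big)(v_x^2+P)\Big)dx=\int\big((R-z\sigma)^2+\Lambda\sigma^2\big)\,dx.
\end{equation}
\end{lem}

\begin{proof}
We have $R=w_{xx}-\frac12\dot V+\sigma$ and $v_x^2+P=y(w_x^2+V)$. By \eqref{ODE}, the left integrand minus the right one is
\begin{multline*}
-\big(\tfrac23V\dot z+\dot Vz\big)(w_x^2+V)+2z(R-\sigma)\sigma+\tfrac23\dot z\sigma^2\\
=2z(\sigma w_{xx}-\dot Vw_x^2)+\tfrac23\dot z\,(w_x^4-3Vw_x^2)
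=\frac d{dx}\Big(2z\big(\tfrac13w_x^3-Vw_x\big)\Big).
\end{multline*}
This has integral zero.
\end{proof}

\subsection{Positivity of $\Lambda$}\label{POSSEC}

\begin{prop}\label{POS}
For every $k\in(0,1)$ we have $\Lambda>0$ wherever $y<14/5$.
\end{prop}

We first locate the values of $z$, and then bound $\dot z$ by a function of $z$.

\begin{lem}\label{SIGNS}
The function $z$ has the following properties.
\begin{itemize}
\item[(i)] $z>0$ everywhere.
\item[(ii)] There is $v_0\in(k,1)$ such that $z<5/8$ for $v<v_0$ and $z>5/8$ for $v>v_0$.
\item[(iii)] $z\le\frac52-\frac{10}{3\pi}$ at $v=1$, and $z<3/2$ for $v\le1$.
\end{itemize}
\end{lem}

\begin{proof}
For a constant $c$, equation \eqref{ODE} can be written as
$$\tfrac23V\dot z+\dot V(z-c)=-v\rho_c(v),\qquad\rho_c(v)=(5-2c)v-5\vb+2ck^2v^{-3}.$$
So $Z_c=|V|^{3/2}(z-c)$ vanishes at $v=k$ and $v=1$, and its derivative has the sign of $-\rho_c$ on $(k,1)$ and the sign of $\rho_c$ outside $[k,1]$. Moreover $z-c$ has the sign of $-\rho_c$ at $v=k$ and the sign of $\rho_c$ at $v=1$.

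Taking $c=0$, so that $\rho_0=5(v-\vb)$, gives (i).

For $c=5/8$, the function $\frac45\rho_c=3v-4\vb+k^2v^{-3}$ is strictly convex, with its minimum at $\sqrt k$. By Lemma \ref{MEAN} its values at $k$ and $1$ are at least $(1-k)^2/k$ and $(1-k)^2$. So $\rho_c>0$ outside $(k,1)$. Since $Z_c$ vanishes at both ends of $(k,1)$, the signs of $\rho_c$ on that interval must be $+,-,+$. This gives (ii).

At $v=1$, \eqref{ODE} gives $z=\frac52(1-\vb)/(1-k^2)$. By Lemma \ref{MEAN} this is at most $\frac52-\frac{10}{3\pi}<\frac32$. Together with (ii), this shows that $\rho_{3/2}(k)>0>\rho_{3/2}(1)$. Being convex, $\rho_{3/2}$ changes sign exactly once on $(k,1)$. Hence $Z_{3/2}<0$ there, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{POS}]
Define a continuous positive function on $(0,5/2)$ by
$$F(z)=\begin{cases}
z\,(3-\frac65t),\quad t=(8z/5)^{2/3},& 0<z\le\frac58,\\[2pt]
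z+\frac12,&\frac58\le z\le\frac{13}{16},\\[2pt]
\frac79(\frac52-z),&\frac{13}{16}\le z<\frac52.
\end{cases}$$
Let $0<v<v_1$ be the largest such interval on which $z<5/2$ and $y<14/5$. By Lemma \ref{SIGNS}, $v_1>1$. We claim that
\begin{equation}\label{BARRIER}
\dot z\le F(z)\qquad\text{for }0<v<v_1.
\end{equation}
As $z$ is analytic and not constant, it takes the values $5/8$ and $13/16$ only at isolated points. We omit these points when differentiating $F(z)$.

Put $\eta=B/y^2$ and $\omega=V/y=A/y-1-\eta$, so that $\dot V=-2y(1-\eta)$. Applying $\frac d{dw}-1$ to \eqref{ODE} eliminates $\vb$:
$$\tfrac23V(\ddot z-\dot z)+\tfrac53\dot V\dot z=y\big((2+6\eta)z-5\big).$$
Therefore $\xi=\dot z-F(z)$ satisfies $\frac23V\big(\dot\xi+(F'-1)\xi\big)+\frac53\dot V\xi=yG$, where
\begin{equation}\label{G}
G=\tfrac23\,\omega\,(1-F')F+\big(\tfrac{10}3F+2z-5\big)+\eta\big(6z-\tfrac{10}3F\big).
\end{equation}
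It follows that the continuous function
$$\Xi=|V|^{5/2}\exp\Big(\int_0^w(F'(z)-1)\,dw\Big)\,\xi$$
vanishes at $v=k$ and $v=1$, and that $\dot\Xi$ has the sign of $G/V$. We now check that $G\le0$ for $v<v_0$ and $G\ge0$ for $v_0<v<v_1$.

\begin{itemize}
\item Let $k\le v<v_0$. Then $z<5/8$, so $0<t<1$, $F'=3-2t\ge1$ and $\frac95z\le F\le\frac98$. Since $\omega\ge0$, all three terms of \eqref{G} are non-positive.

\item Let $v<k$. Again $z<5/8$. Since $A/y>2$, we have $0<-\omega\le\eta-1$. Hence
\begin{align*}
G&\le(\eta-1)\big(\tfrac23(F'-1)F+6z-\tfrac{10}3F\big)+8z-5\\
&=-\tfrac85(\eta-1)\,z\,t(1-t)+8z-5\le0.
\end{align*}

\item Let $v>v_0$ and $z<13/16$. Then $G=\frac13(2+\eta)(8z-5)\ge0$.

\item Let $v_0<v<v_1$ and $z>13/16$. Then $F\le\frac95z$, so the last term of \eqref{G} is non-negative. The first two add up to $\frac{32}{27}(\omega+\frac9{14})F$. This is non-negative, since $\omega\ge0$ for $v_0<v\le1$, and $\omega\ge y^{-1}-1\ge-\frac9{14}$ for $1\le y\le\frac{14}5$.
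\end{itemize}
Thus $\Xi$ is non-decreasing on $(0,k)$ and $(v_0,1)$, and non-increasing on $(k,v_0)$ and $(1,v_1)$. So $\Xi\le0$, which proves \eqref{BARRIER}.

For $1\le v<v_1$ we have $z>5/8$, so \eqref{BARRIER} gives $\dot z\le\frac79(\frac52-z)$. By Lemma \ref{SIGNS}(iii),
$$\frac52-z\ge\frac{10}{3\pi}\,v^{-7/9}\ge\frac{10}{3\pi}\Big(\frac{14}5\Big)^{-7/18}=0.7109\ldots$$
Hence $v_1^2=14/5$, and $0<z<1.79$ on the whole interval $0<v<v_1$.

By \eqref{BARRIER}, it remains to see that $F(z)<\frac32z(2-z)$ for $0<z\le1.79$. On the first piece this holds because $\frac65t\ge\frac{48}{25}z>\frac32z$. On the second, the difference of the two sides is $\frac12(3z-1)(1-z)>0$. On the third, the difference is concave, is positive at $13/16$, and equals $0.56385-0.55222\ldots>0$ at $1.79$.
\end{proof}

\subsection{Completion of the proof}

Let $\Phi$ be the functional \eqref{SOS}. On $E$ we have $R=\sigma=0$, so $\Phi_E=0$. Also $[\int(v_x^2+P)\,dx]=[N]+A[M]$. Using the left side of \eqref{SOS}, and then Lemma \ref{AFF}, \eqref{BASIC} and Lemma \ref{MOB} in turn, we get
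$$\Phi(\Omega)=[\Phi]\le\int_{\partial\Omega}R^2dx+5[N]+5A[M]\le\tfrac54A[M]\le0.$$
On the other hand, $\Lambda>0$ along $\partial\Omega$ by Lemma \ref{APRIORI} and Proposition \ref{POS}. The right side of \eqref{SOS} therefore forces $\sigma=0$ and $R=0$ on $\partial\Omega$.

The equation $R=0$ says that $y_{\theta\theta}+4y=2A$. So $y=A/2+r\cos2(\theta-\theta_0)$ for some $r\ge0$ and $\theta_0$. At $\theta_0$ the equation $\sigma=0$ gives $P=0$, whence $A/2+r=1$. After a rotation, $\Omega$ and $E$ have the same curvature as a function of $\theta$, and so they are congruent. This proves Theorem \ref{INEQ}. \qed

\section{Proof of Theorem \ref{MAIN} and its corollaries}\label{LAST}

Let $\Omega$ be strictly convex and isospectral to $E$. By \S\ref{HEAT} the two domains have the same $|\Omega|$, $L$ and $H$. By Proposition \ref{MMINV} they have the same $\I_3$, $\I_5$ and $\I_7$. The equality case of Theorem \ref{INEQ} now gives Theorem \ref{MAIN}. \qed

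\subsection{Curvature of an isospectral domain}

As in \cite{HZ2}, we use heat invariants to control the curvature when convexity is not assumed. Let $\Omega$ be any domain isospectral to $E$, and rescale so that $L=2\pi$. The boundary is a single curve, and $f=\kappa-1$ has mean zero. By \eqref{HEATINV}, the numbers
$$S=\int f^2ds\qquad\text{and}\qquad\int(f_s^2-\gamma f^4)\,ds$$
are the same for $\Omega$ and $E$. Put $D=\int_{\partial E}\kappa_s^2\,ds$ and $m=\max_{\partial\Omega}f^2$. Since $f$ vanishes somewhere, $m\le\int|ff_s|\,ds$. Therefore
\begin{equation}\label{SUP}
\int_{\partial\Omega}f_s^2\,ds\le D+\gamma Sm,\qquad m^2\le SD+\gamma S^2m.
\end{equation}
In particular $m$ and $\|\kappa\|_{H^1}$ are bounded in terms of $E$ alone.

\subsection{Proof of Corollary \ref{LOCAL}}

Suppose that $\Omega_j$ are isospectral but not congruent to $E$, and that $\partial\Omega_j$ lies within $1/j$ of $\partial E$. By \eqref{SUP}, the positively oriented arclength parametrizations of $\partial\Omega_j$ are bounded in $H^3$. A subsequence converges in $C^2$ to a closed unit speed curve in $\partial E$. This curve has total curvature $2\pi$, so it is positively oriented and its curvature is positive. Hence some $\Omega_j$ is strictly convex, which contradicts Theorem \ref{MAIN}.

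For a deformation, the set of $\epsilon$ with $\Omega_\epsilon$ congruent to $E$ is closed. It is open by the first part, and it contains $0$. So it is all of $[0,1]$. \qed

\subsection{Proof of Corollary \ref{EXPLICIT}}

By Theorem \ref{MAIN} it suffices to show that $\Omega$ is strictly convex. If it is not, then $m\ge1$, and \eqref{SUP} gives $1\le SD+\gamma S^2$. On $E$ the function $f$ has period $\pi$, so $S\le D/4$ by Wirtinger's inequality. Since $\gamma\le37/8$,
\begin{equation}\label{CONTRA}
1\le\tfrac{69}{128}D^2.
\end{equation}

The number $D$ is the scale invariant quantity $(L/2\pi)^3\int\kappa_s^2\,ds$ of $E$. We may therefore compute it with $\kappa^{2/3}=y=1+r\cos2\theta$, where $r=e^2/(2-e^2)\le1/5$ and $e$ is the eccentricity. This gives
$$D=\Big(\frac1{2\pi}\int y^{-3/2}d\theta\Big)^3\cdot9r^2\int y^{5/2}\sin^22\theta\,d\theta.$$
The mean of $y^{-2}$ for $d\theta/2\pi$ is $(1-r^2)^{-3/2}$, and the mean of $y^3$ for $\sin^22\theta\,d\theta/\pi$ is $1+\frac34r^2$. By H\"older's inequality,
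$$D\le9\pi r^2\big(1+\tfrac34r^2\big)(1-r^2)^{-27/8}<1.34.$$
Then $\frac{69}{128}D^2<0.97$, which contradicts \eqref{CONTRA}. \qed

\end{document}
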